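\documentclass[3p]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\begin{frontmatter}

\title{Duality of critical interfaces in four-state Potts model: logarithmic corrections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Fortuin--Kasteleyn cluster boundaries and their external perimeters in the critical four-state Potts model on an $L\times L$ torus. The ratio of their mean lengths is proved to lie between two negative powers of $\ln L$. Hence both have dimension $3/2$, as duality predicts, but they cannot both follow a pure power law. The four-arm and five-arm probabilities at distance $n$ are shown to be of order $n^{-2}\ln n$ and $n^{-2}/\ln n$.
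\end{abstract}
\end{frontmatter}

\section{Introduction}

Critical interfaces of planar lattice models are by now well understood in the scaling limit, where they become SLE curves~\cite{schramm}. The length of a lattice interface contains more information than this limit, because it depends on all scales between the lattice spacing and the size of the system. The difference is especially visible in the four-state Potts model.

We use the Fortuin--Kasteleyn (FK) representation~\cite{grimmett} of the $q$-state Potts model on the square lattice. Each bond is open or closed, and a configuration has weight
\begin{equation}\label{eq:fk}
p^{\#\mathrm{open}}(1-p)^{\#\mathrm{closed}}\,q^{\#\mathrm{clusters}}.
\end{equation}
The critical point is $p=\sqrt q/(1+\sqrt q)$, and $q=4$ is the largest value for which the transition is continuous. All our results concern $q=4$, $p=2/3$.

Duplantier~\cite{duplantier} predicted that the dimensions of a cluster boundary and of its external perimeter (EP) obey $(d_{FK}-1)(d_{EP}-1)=1/4$, both being $3/2$ at $q=4$. After earlier simulations~\cite{asikainen,adams}, Zatelepin and Shchur~\cite{zs} tested this by measuring the mean lengths $l_{FK}$ and $l_{EP}$ of interfaces that wind around a torus. Their fits agree with theory for $q\le3.5$. At $q=4$ they give $1.534(1)$ and $1.405(1)$, and the disagreement was attributed to logarithmic corrections. Such corrections are predicted by the renormalization group~\cite{cns} and were calculated for cluster geometry by Aharony and Asikainen~\cite{aa}.

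On the rigorous side, recent preprints establish convergence of FK interfaces to SLE for $1\le q\le4$~\cite{oai1}; see also~\cite{adhlm} for $q=4$. For $q<4$ the number of steps of an FK interface obeys a pure power law~\cite{oai2}, and the exponents of perimeters and spin interfaces follow from convergence together with~\cite{wu,dmt,ksl}. At $q=4$ the probability that governs the boundary length is known up to a factor $L^{o(1)}$~\cite{chen}. These results do not resolve powers of $\ln L$ at $q=4$, and we know of no earlier proof of a logarithmic correction in this model.

We prove that there are constants $0<a\le b<\infty$ such that, for large $L$,
\begin{equation}\label{eq:main}
(\ln L)^{-b}\le \frac{l_{EP}(L)}{l_{FK}(L)}\le(\ln L)^{-a}.
\end{equation}
With~\cite{chen} this proves the duality relation at $q=4$ for the lattice perimeter of~\cite{zs}. It also shows that the power-law forms fitted there cannot hold for both lengths. For two related quantities we find the exact power of the logarithm: the four-arm probability is of order $n^{-2}\ln n$, as predicted in~\cite{aa}, and the five-arm probability is of order $n^{-2}/\ln n$. For $1\le q<4$ the latter is of order $n^{-2}$~\cite{dmt}. The main new tool is an exact identity between the variance of the winding of a loop and the number of its self-contacts.

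Section 2 recalls the crossing estimates that we use. Section 3 defines the interfaces. The identity is derived in section 4, and section 5 contains the estimates and a comparison with published data.

\section{Crossing estimates}

Let $\phi$ be the critical measure in the plane. It is self-dual, and a \emph{dual path} is a path of the dual lattice that crosses closed bonds only. We write $\Lambda_r$ for a square box of radius $r$ and $\Ann(r,R)=\Lambda_R\setminus\Lambda_r$. Positive constants $c,C$ may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

An \emph{arm} is an open or dual path leading to $\partial\Lambda_n$. We need four arm events.
\begin{itemize}
\item $A_2(n)$: the central site $x$ has an open arm, and a given adjacent dual site $x^*$ has a dual arm.
\item $A_4(n)$: both ends of the central bond have open arms, and both dual sites next to it have dual arms. The bond itself is not used.
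\item $A_3(n)$, $A_5(n)$: as $A_2(n)$, $A_4(n)$, but one marked dual arm is \emph{doubled}, that is, replaced by two arms that cross no common bond.
\end{itemize}
Put $\pi_j(n)=\phi(A_j(n))$. Let $\pi_j(r,R)$ be the probability that the same cyclic sequence of arms crosses $\Ann(r,R)$, and let $\pi_6(r,R)$ refer to six alternating arms. The following facts are known.

(i) \emph{FKG inequality}~\cite{grimmett}. Increasing functions of the configuration are positively correlated, also after the states of some bonds are fixed. The measure is monotone in the boundary conditions.

(ii) \emph{RSW estimates}~\cite{dst,dm}. A rectangle of fixed shape has an open crossing with probability at least $c$, whatever the configuration at a distance comparable to its size. The same holds for dual crossings. Consequently all clusters are finite, and the probability of an event in $\Lambda_r$ changes by at most a constant factor when we condition on the outside of $\Lambda_{2r}$. An open path crosses $\Ann(r,R)$ with probability at most $C(r/R)^c$ under any boundary conditions, and so does a dual path. Applying this in the sector left unexplored after $j$ alternating arms have been found gives
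\begin{equation}\label{eq:extra}
\pi_{j+2}(r,R)\le C(r/R)^c\,\pi_j(r,R),\qquad j=2,4.
\end{equation}

(iii) \emph{Strong arm separation}~\cite{gmm}. Take an arm event with both open and dual arms, and fix any compatible configuration in $\Lambda_r$. Given that the arms reach $\partial\Lambda_{2r}$, they are well separated there with probability at least $c$. The same holds for arms going inward, given any configuration outside. At the cost of a constant factor, well separated arms can be continued along prescribed disjoint corridors of width and length comparable to $r$, and joined to other such arms. The underlying result~\cite[Theorem 1]{gmm} holds for arbitrary tilings of the plane. It therefore covers arms starting at a prescribed bond or pair $x,x^*$, and arms that share sites but not bonds (subdivide the tiles that represent sites).

By (ii) and (iii), a pattern made of arm events in disjoint annuli linked by corridors has probability comparable to the product of the arm probabilities. We call this \emph{gluing}. In particular $\pi_j(R)\asymp\pi_j(r)\pi_j(r,R)$ and $\pi_j(2r)\asymp\pi_j(r)$.

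\section{Definition of interfaces}

\subsection{Boundary loops}

Clusters are separated from dual clusters by loops on the medial lattice. The edges of this lattice are called \emph{segments}. Each segment lies between a site and a dual site, and we orient it with the site on its left. A loop \emph{visits} a bond $v$ when it passes its midpoint. There it makes a quarter turn $\tau_v$, where $\tau_v=+1$ (left) if $v$ is closed and $\tau_v=-1$ if $v$ is open. Each bond receives two visits in all. The total turning $T$ of a loop is $+4$ if the loop is counterclockwise, $-4$ if it is clockwise, and $0$ if it is noncontractible on a torus.

Changing the state of one bond either merges two loops or splits one. By Euler's formula, the weight~\eqref{eq:fk} is proportional to $2^{\#\mathrm{loops}}$ on a planar graph. On the torus this is true up to a bounded factor.

A piece of a loop is called an \emph{interface}. We use two standard consequences of (ii)~\cite{dm,chen}. For fixed $\varepsilon>0$, the maximal number of disjoint interfaces of diameter at least $\varepsilon r$ in $\Lambda_r$ has an exponential tail, uniformly in $r$. Also, the endpoints of the interfaces crossing $\Ann(r,2r)$ are at least $\delta r$ apart with probability tending to one as $\delta\to0$.

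\subsection{Gates and external perimeter}

Let $\lambda$ be a noncontractible loop on the $L\times L$ torus. A closed bond visited twice by $\lambda$ is a \emph{gate}: it is the entrance, one lattice spacing wide, of a fjord. Opening it cuts a contractible loop off $\lambda$. As in~\cite{zs}, the \emph{external perimeter} of $\lambda$ is the noncontractible loop that remains when all its gates are opened.

Let $l_{FK}(L)$ and $l_{EP}(L)$ be the expected total lengths of the noncontractible loops and of their external perimeters. Averaging per loop would divide both by the expected number of such loops, which is of order one.

\begin{lemma}\label{lem:torus}
$l_{FK}(L)\asymp L^2\pi_2(L)$ and $l_{EP}(L)\asymp L^2\pi_3(L)$.
\end{lemma}

\begin{proof}
All $4L^2$ segments are equivalent. Fix one, $e$, between $x$ and $x^*$. It lies on a noncontractible loop exactly when the cluster of $x$ and the dual cluster of $x^*$ both contain noncontractible cycles.

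In that case $e$ is missing from the external perimeter exactly when $x^*$ is surrounded by a contractible circuit with a single closed bond. Indeed, the loop can leave and enter such a circuit only at that bond, which is then a gate cutting off $e$. Conversely, the shore of a fjord together with its gate contains such a circuit.

The upper bounds now follow from (ii) and Menger's theorem in $\Lambda_{L/8}$. For the lower bounds, glue the open arm to a noncontractible open cycle and the dual arm to a parallel dual cycle. In the case of $A_3$, close the two dual arms into such a cycle through $x^*$. This cycle crosses every contractible circuit around $x^*$ at two different bonds at least.
\end{proof}

\subsection{Two arcs of a loop}

From now on we work in the plane. Let $n=2^h$ be large. Take two segments $e,e'$ at distance $4n$ on the same straight line of the medial lattice. Their sites are $x,x'$ and their dual sites are $x^*,x'^*$. Boxes are centred at $e$.

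Let $H$ be the event that $e$ and $e'$ lie on one loop, that is, $x$ is connected to $x'$ and $x^*$ to $x'^*$. Gluing gives $\phi(H)\asymp\pi_2(n)^2$. Write $\Pp=\phi(\,\cdot\mid H)$, with expectation $\E$. By (ii), (iii) and~\eqref{eq:extra},
\begin{equation}\label{eq:two}
\Pp(\text{more than two interfaces cross }\Ann(r,R))\le C(r/R)^c,\qquad r<R\le n.
\end{equation}
Similarly $\Pp(F)\le C\phi(F)$ if the event $F$ depends only on bonds whose distance from $\{e,e'\}$ is comparable to some $r\le n$. So the two facts at the end of section 3.1 also hold under $\Pp$ for such regions.

On $H$ the loop consists of an arc $\gamma_1$ from $e$ to $e'$ and an arc $\gamma_2$ from $e'$ to $e$. Let $W_1,W_2$ be their total turnings, so that $W_1+W_2=T=\pm4$. Let $F_v$ be the event that both arcs visit the bond $v$. The signed number of contacts between the arcs is
\[
Z=\sum_v\tau_v\one_{F_v}.
\]
Reflection in the line through $e$ and $e'$, combined with duality, preserves $\Pp$ and reverses all turns. Hence $\E W_1=\E W_2=\E T=0$.

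\section{Winding and contacts of boundaries}

We start with a sum rule. It is a form of the known vertex relation for the parafermionic observable at $q=4$~\cite{smirnov,dc}.

\begin{lemma}\label{lem:sum}
Fix the states $\xi$ of a finite set $S$ of bonds. Let $\lambda$ be the loop through a given segment, and let $T_S(\lambda)$ be the sum of its turns at bonds of $S$. Then $\phi[T_S(\lambda)\mid\xi]=\phi[T(\lambda)\mid\xi]$.
\end{lemma}

\begin{proof}
First use the weight $2^{\#\mathrm{loops}}$ on a torus. Take $v\notin S$ and pair the configurations that differ only at $v$. Either $\lambda$ visits $v$ in both or in neither. In the first case, one configuration has a single visit, with some turn $\tau$. The other has two visits, each with turn $-\tau$; it has one loop fewer and so half the weight. The mean turning of $\lambda$ at $v$ is thus zero. Summing over $v\notin S$ gives the identity on the torus.

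By (ii), with probability tending to one $\Ann(\sqrt L,L/4)$ contains a dual circuit. Inside the outermost one the measure is~\eqref{eq:fk} with free boundary conditions. Hence the torus measures converge locally to $\phi$. Both $T_S$ and $T$ are bounded, and $\lambda$ is finite under $\phi$, so the identity passes to the limit.
\end{proof}

Next we show that distant scales are nearly independent under $\Pp$. The coupling follows~\cite{gps}.

\begin{lemma}\label{lem:mix}
Let $r<R\le n$, and let $\xi$ be a configuration in $\Lambda_r$ compatible with $H$. The restrictions of $\Pp(\,\cdot\mid\xi)$ and $\Pp$ to the outside of $\Lambda_R$ differ by at most $C(r/R)^c$ in total variation. The same holds around $e'$.
\end{lemma}

\begin{proof}
Let $F$ be an event outside $\Lambda_{8r}$. By (ii) and (iii),
\[
\phi(\xi,F,H)\asymp\phi(\xi,\ x\text{ and }x^*\text{ are connected to }\partial\Lambda_{2r})\;
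\phi(F,\ x'\text{ and }x'^*\text{ are connected to }\Lambda_{4r}).
\]
Therefore $\Pp(F\mid\xi)\ge c\,\Pp(F)$.

Trace every interface outward from $\partial\Lambda_{8r}$, along or against its orientation, until it returns or reaches $\partial\Lambda_{Kr}$. Call the endpoints on $\partial\Lambda_{Kr}$ \emph{tips}. By~\eqref{eq:two} we can fix $K$ so that there are exactly two tips with $\Pp$-probability at least $1/2$.

In that case the traced interfaces and the strands inside $\Lambda_{8r}$ form closed loops and one arc joining the tips. On $H$ this arc contains $e$. Changing the inside of $\Lambda_{8r}$ subject to this condition multiplies the weights of all completions by the same factor and does not affect $H$. So the conditional law of the remaining bonds depends only on the traced interfaces.

Two copies started from different configurations in $\Lambda_r$ can thus be coupled so that, with probability at least $c/2$, they have the same traced interfaces with two tips, and then agree outside $\Lambda_{8r}$. If this fails, reveal both copies in $\Lambda_{2Kr}$ and try again. The number of available attempts is of order $\ln(R/r)$.
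\end{proof}

The next estimate is known for the arms of Bernoulli percolation~\cite{yao}.

\begin{lemma}\label{lem:var}
$\E W_1^2\asymp\E W_2^2\asymp\ln n$.
\end{lemma}

\begin{proof}
The two arcs are treated in the same way, so consider $\gamma_1$.

\emph{Upper bound.} The turning angle of a simple arc is the sum of its winding angles about its two endpoints. It is enough to bound the variance of the winding about $e$. Up to a bounded term this is $\theta_1+\dots+\theta_{h+1}$. Here $\theta_k$, for $k\le h$, is the angle swept between the first exits from $\Lambda_{2^{k-1}}$ and from $\Lambda_{2^k}$, and $\theta_{h+1}$ is the angle swept afterwards.

Join the two ends of the $k$-th piece by a circular arc around $e$ and a radial segment. An excursion of the piece from this path adds at most one full turn about $e$, and none unless its diameter is at least $c2^k$. By the tail bound of section 3.1, all moments of $\theta_k$ are bounded uniformly in $k$ and $n$.

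Let $i<k\le h$ and $j=\lfloor(i+k)/2\rfloor$. The angle $\theta_i$ is determined in $\Lambda_{2^i}$. If only two interfaces cross $\Ann(2^j,2^{k-1})$, then $\theta_k$ is determined outside $\Lambda_{2^j}$. So~\eqref{eq:two}, Lemma~\ref{lem:mix} and H\"older's inequality give $|\Cov(\theta_i,\theta_k)|\le C2^{-c(k-i)}$. The variance of the sum is therefore at most $Ch$.

\emph{Lower bound.} Take $ch$ disjoint annuli $\Ann(r,2K^2r)$ in $\Lambda_n$. In each, trace the interfaces outward from $\partial\Lambda_r$ to $\partial\Lambda_{Kr}$, and inward from $\partial\Lambda_{2K^2r}$ to $\partial\Lambda_{2Kr}$. Call the annulus good if each tracing has exactly two tips, at least $\delta r$ apart. For suitable fixed $K$ and $\delta$, each annulus is good with probability at least $1/2$.

Condition on all bonds except the untraced bonds of good annuli. Then $H$ says that in each good annulus the inner tips are joined to the outer tips, in the only way allowed by orientation. The number of loops is additive over these annuli, so they are conditionally independent, and $W_1$ is a constant plus one term from each.

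The region $\Ann(Kr,2Kr)$ is untraced and the tips are separated. By RSW we can join them by an open and a dual path along a corridor making any fixed number of turns around $e$, with probability bounded below. Two corridors with sufficiently different numbers of turns give different values of the term. Each term thus has conditional variance at least $c$, and $\E W_1^2\ge ch$.
\end{proof}

We can now prove the identity on which the results rest.

\begin{lemma}\label{lem:id}
The variable $Z$ is integrable, $\E[Z\mid\gamma_1]=\E[W_2\mid\gamma_1]$, and
\begin{equation}\label{eq:id}
-\E[TZ]=\E W_1^2+\E W_2^2-16 .
\end{equation}
\end{lemma}

\begin{proof}
On $F_v$, changing the state of $v$ doubles the weight. It splits the loop into a loop $\lambda\ni e$ and a loop $\lambda'\ni e'$, both visiting $v$. Condition on $\lambda$ and apply Lemma~\ref{lem:sum} to $\lambda'$, with $S$ the set of bonds visited by $\lambda$. The loop $\lambda'$ stays on one side of $\lambda$, so all its turns at $S$ have the same sign. Their expected number is then at most $4$. Hence $\sum_v\phi(H\cap F_v)\le2$, and $Z$ is integrable.

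Conditioning $\Pp$ on $\gamma_1$ amounts to conditioning $\phi$ on the bonds visited by $\gamma_1$. The turns of the whole loop at these bonds add up to $W_1+Z$. Lemma~\ref{lem:sum} gives $\E[Z-W_2\mid\gamma_1]=0$. In the same way $\E[Z-W_1\mid\gamma_2]=0$.

Let $f(w)=\max(-M,\min(w,M))$. Multiply the two relations by $f(W_1)$ and $f(W_2)$, average, and add:
\[
\E[(f(W_1)+f(W_2))Z]=\E[f(W_1)W_2+f(W_2)W_1].
\]
Since $|f(W_1)+f(W_2)|\le4$, dominated convergence as $M\to\infty$ gives $\E[TZ]=2\E[W_1W_2]$. Finally, $(W_1+W_2)^2=16$.
\end{proof}

\section{Estimates and results}

\begin{theorem}\label{thm}
At $q=4$, $p=2/3$, for $n\ge2$,
\[
\pi_4(n)\asymp\frac{\ln n}{n^2},\qquad \pi_5(n)\asymp\frac1{n^2\ln n}.
\]
Moreover, there are $0<a\le b<\infty$ such that~\eqref{eq:main} holds for all large $L$.
\end{theorem}

The right side of~\eqref{eq:id} is of order $\ln n$. We first show that the left side is of order $m(n):=n^2\pi_4(n)$, the number of contacts at scale $n$. The other two statements are deduced from this.

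\subsection{Four arms}

\emph{Upper bound.} For a bond $v$ put
\[
\chi_v=-\Cov(T,\tau_v\one_{F_v}\mid\gamma_1).
\]
This vanishes unless $\gamma_1$ visits $v$ exactly once. We claim that $\chi_v\ge0$.

The loop is clockwise exactly when the cluster of $x$ contains a circuit around $x^*$, so $-T$ is increasing. A segment belongs to the loop exactly when its site is connected to $x$ and its dual site to $x^*$. If $v$ is closed, both dual sites next to it are already connected to $x^*$ along $\gamma_1$. Then $F_v$ says that the other end of $v$ is connected to $x$, which is an increasing event. If $v$ is open, $F_v$ is decreasing by duality. In both cases $\tau_v\one_{F_v}$ is increasing, and the claim follows from (i). By Lemmas~\ref{lem:var} and~\ref{lem:id},
\begin{equation}\label{eq:cov}
\sum_v\E\chi_v=-\E[TZ]+\E\bigl[\E[T\mid\gamma_1]\,W_2\bigr]\le C\ln n .
\end{equation}

Let $s=Kn$ and $r=K^2n$, with a large $K$ to be chosen; until then the constants do not depend on $K$. Take $v\in\Ann(2r,3r)$ and put $\Pi=\pi_4(n,r)\pi_4(r)$. The event $F_v$ requires two arms at each of $e,e'$, four arms across $\Ann(8n,r)$ and four arms at $v$. Hence
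\begin{equation}\label{eq:far}
\Pp(F_v)\le C\Pi .
\end{equation}

Let $G$ be the following event, which depends only on $\gamma_1$. Exactly one excursion $\Gamma$ of $\gamma_1$ from $\Lambda_{8n}$ reaches $\partial\Lambda_s$; it also reaches $\partial\Lambda_{2r}$; and of the two parts into which it cuts the outside of $\Lambda_{8n}$, the unbounded one is on its right.

On $G$, if $\gamma_2$ stays in $\Lambda_r$, then the farthest point of the loop lies on $\Gamma$ and $T=+4$. Otherwise $\Ann(s,r)$ is crossed by an open path on the right of $\Gamma$ or by a dual path on its left. In this annulus $\gamma_1$ borders the right part by closed bonds and the left part by open bonds. So (i) and (ii) give $\Pp(T=-4\mid\gamma_1)\le CK^{-c}$ on $G$. Using $\chi_v\ge0$ and~\eqref{eq:far}, we obtain
\begin{equation}\label{eq:chi}
\E\chi_v\ge8\,\Pp(G,\ F_v,\ v\text{ closed},\ T=-4)-CK^{-c}\Pi .
\end{equation}

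To bound the probability in~\eqref{eq:chi}, consider the following pattern.
\begin{itemize}
\item A dual path runs from $x^*$ out to $v$, crosses it, and returns to $x'^*$. The bounded region that it cuts from the outside of $\Lambda_{8n}$ is on its left.
\item An open path runs from the left end of $v$ inward through this region, passes between $x^*$ and $x'^*$, and goes out to an open circuit around $\Lambda_{4r}$.
\item The other end of $v$ is joined to this circuit, and $x,x'$ are joined to the open path.
\end{itemize}
The pattern uses the same arms as~\eqref{eq:far}, so by gluing its $\Pp$-probability is at least $c\Pi$. It forces $T=-4$. The bond $v$ is the only closed bond of a circuit separating $e$ from $e'$. So both arcs visit it, and $\gamma_1$ does so on the left of the dual path. It follows that $G$ holds unless six interfaces cross $\Ann(8n,s)$. By~\eqref{eq:extra} this exception has probability at most $CK^{-c}\Pi$.

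Now fix $K$ so large that~\eqref{eq:chi} gives $\E\chi_v\ge c\Pi$. Summing over $v\in\Ann(2r,3r)$ and using~\eqref{eq:cov}, we get $m(n)\le C\ln n$.

\emph{Lower bound.} Let $r$ now be the distance from an arbitrary bond $v$ to $\{e,e'\}$. We claim that
\begin{equation}\label{eq:term}
\bigl|\E[T\tau_v\one_{F_v}]\bigr|\le C\pi_4(r)\min(r/n,\,n/r)^c .
\end{equation}
If $r$ is of order $n$ or larger, this follows by counting arms as in~\eqref{eq:far}. Otherwise suppose that $v$ is near $e$, the case of $e'$ being the same. Put $s=r^{2/3}n^{1/3}$ and $s'=r^{1/3}n^{2/3}$.

Replace $F_v$ by the event $\tilde F_v$ that both arcs, followed from $e$, visit $v$ before leaving $\Lambda_s$. Replace $T$ by $\tilde T$, which equals $T$ if only two interfaces cross $\Ann(s',n)$ and is zero otherwise. These changes matter only if there are four arms at $v$ and four arms across $\Ann(2r,s)$ or $\Ann(s',n)$. By~\eqref{eq:extra} the error is within the bound~\eqref{eq:term}.

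Now $\tau_v\one_{\tilde F_v}$ is determined in $\Lambda_s$, and $\Pp(\tilde F_v)\le C\pi_4(r)$. The variable $\tilde T$ is determined outside $\Lambda_{s'}$, since orientation can be read at the farthest point of the loop. From $\E T=0$, \eqref{eq:two} and Lemma~\ref{lem:mix}, the conditional mean of $\tilde T$ given $\Lambda_s$ is at most $C(r/n)^c$ in absolute value. This proves~\eqref{eq:term}.

Summing~\eqref{eq:term} over $v$, and using~\eqref{eq:id} and Lemma~\ref{lem:var}, gives
\[
ch\le\sum_{k\ge1} m(2^k)\,2^{-c|k-h|}.
\]
We already know that $m(2^k)\le Ck$. So for a large constant $J$ the terms with $|k-h|>J$ contribute less than half of the left side. The other terms add up to at most $Cm(n)$. Hence $m(n)\asymp\ln n$, first for $n=2^h$ and then for all $n$.

\subsection{Five arms}

Put
\[
w_k=4^k\pi_5(2^k),\qquad \rho_j(k)=\pi_{j+1}(2^k)/\pi_j(2^k),\quad j=2,4.
\]
We must show that $w_k\asymp1/k$. By section 5.1, $w_k\asymp k\rho_4(k)$.

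Suppose a box has a dual crossing from bottom to top. Call a bond \emph{pivotal} if every such crossing passes through it. The ends of a pivotal bond are joined by open paths to the left and right sides. By Menger's theorem, the last pivotal bond along the crossing, and no other, has a doubled dual arm to the top. This uniqueness is the classical way of counting five-arm points~\cite{ksz}.

\emph{Lower bound.} Let $X$ count the bonds of $\Lambda_n$ that are pivotal for $\Lambda_{4n}$ and have two dual paths to the top which are disjoint outside $\Lambda_{3n}$. Gluing gives $\phi[X]\ge cm(n)$. Two bonds at distance $d$ are both counted with probability at most $C\pi_4(d)^2\pi_4(d,n)\le C\pi_4(d)\pi_4(n)$. Therefore
\[
\phi[X^2]\le Cm(n)\sum_{k\le h}m(2^k)\le Cm(n)h^2,
\]
and $\phi(X>0)\ge c/h$ by the Cauchy--Schwarz inequality. If $X>0$, the last pivotal bond lies in $\Lambda_{3n}$ and has five arms to distance $n$. Hence $w_h\ge c/h$.

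\emph{Upper bound.} We first prove that, for $j=2,4$ and $k\le h$,
\begin{equation}\label{eq:decay}
\rho_j(h)\le C\rho_j(k)\exp\Bigl(-c\sum_{i=k}^hw_i\Bigr).
\end{equation}
Let $r=2^i\le n/64$, and fix a configuration $\xi$ in $\Lambda_r$ compatible with $A_j(n)$. Take a box $B$ of radius $2r$ centred on $\partial\Lambda_{8r}$. For $v$ in the middle half of $B$, let $D_v$ be the following pattern.
\begin{itemize}
\item $A_j(n)$ holds, and its marked dual arm crosses $B$ from bottom to top.
\item The bond $v$ is the last pivotal bond of $B$.
\item The two open arms of $v$ are joined inside $\Lambda_{16r}$, on either side of the marked arm, to the neighbouring open arm from the centre.
\end{itemize}
The events $D_v$ are disjoint. On $D_v$ every dual path from the marked site to $\partial\Lambda_{32r}$ must cross $v$ (the central bond being excluded if $j=4$). So $A_{j+1}(32r)$ fails. By (ii) and (iii),
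\[
\phi(D_v\mid\xi)\ge c\,\phi(A_j(2r)\mid\xi)\,\pi_5(r)\,\pi_j(r,n)\ge c\,\pi_5(r)\,\phi(A_j(n)\mid\xi).
\]

Put $u_i=\phi(A_{j+1}(2^i)\mid A_j(n))$. Summing the last bound over $v$ shows that $w_i\le C$. Summing also over $\xi\in A_{j+1}(r)$ gives $u_{i+5}\le(1-cw_i)u_i$. Since $u_h=\rho_j(h)$, $u_k\le C\rho_j(k)$ and $w_i\asymp w_{i+1}$, inequality~\eqref{eq:decay} follows.

In particular $\rho_4(i)\ge c\rho_4(h)$ for $i\le h$, so $w_i\ge cw_h$ for $h/2\le i\le h$. Put $z_h=hw_h\asymp h^2\rho_4(h)$. Then~\eqref{eq:decay} with $j=4$ and $k=\lfloor h/2\rfloor$ gives
\[
z_h\le C\,z_{\lfloor h/2\rfloor}\,e^{-cz_h}.
\]
Thus either $z_h\le c^{-1}\ln C$ or $z_h\le z_{\lfloor h/2\rfloor}$. By induction $z_h$ is bounded, and $w_h\asymp1/h$.

\subsection{Length of the external perimeter}

By Lemma~\ref{lem:torus}, $l_{EP}/l_{FK}\asymp\rho_2(h)$ when $L\asymp2^h$. Inequality~\eqref{eq:decay} with $j=2$, $k=1$ and $w_i\ge c/i$ gives $\rho_2(h)\le Ch^{-c}$. This is the upper bound in~\eqref{eq:main}.

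For the lower bound, condition on $A_2(n)$. Consider the bonds crossed by every dual path from $x^*$ to $\partial\Lambda_n$, in the order in which they are crossed. Let $\sigma_k$ be the conditional probability that the first of them lies outside $\Lambda_{2^k}$ or that there is none. For $k\le h-3$,
\begin{equation}\label{eq:sigma}
\sigma_k\asymp\rho_2(k).
\end{equation}
Indeed, by Menger's theorem the event implies $A_3(2^{k-1})$. Conversely, it is produced by gluing: take three arms to $\partial\Lambda_{2^{k+1}}$, merge the two dual arms there, and continue with two arms to $\partial\Lambda_n$.

Suppose that the first such bond $v$ lies in $\Ann(2^k,2^{k+1})$. It has a doubled dual arm back to $x^*$ and a dual arm to $\partial\Lambda_n$. It is also the only closed bond of a circuit around $x^*$, which supplies two open arms. So there are three arms from the centre to $\partial\Lambda_{2^{k-1}}$, five arms from $v$ to distance $2^{k-2}$, and two arms across $\Ann(2^{k+2},n)$. Summing over $v$ and using~\eqref{eq:sigma},
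\[
\sigma_k-\sigma_{k+1}\le C\rho_2(k)\,w_k\le (C_1/k)\,\sigma_k .
\]
Iterate this from a fixed $k_0>2C_1$, for which $\sigma_{k_0}\ge c$ by~\eqref{eq:sigma}. We obtain $\rho_2(h)\asymp\sigma_{h-3}\ge c\,h^{-2C_1}$. This completes the proof of Theorem~\ref{thm}.\qed

\subsection{Dimensions and comparison with published data}

Chen et al.~\cite{chen} proved that $\pi_2(n)=n^{-1/2+o(1)}$. With Lemma~\ref{lem:torus} and Theorem~\ref{thm} this gives
\[
l_{FK}(L)=L^{3/2+o(1)},\qquad l_{EP}(L)=L^{3/2+o(1)}.
\]
So $(d_{FK}-1)(d_{EP}-1)=1/4$ at $q=4$. If both lengths had the form $AL^{d}(1+o(1))$ used in~\cite{zs}, their ratio would have a positive limit. This is excluded by~\eqref{eq:main}. The results are collected in Table~\ref{tab}.

\begin{table}[ht]
\centering
\begin{tabular}{lll}
\hline
quantity & predicted in~\cite{aa} & proved here\\
\hline
$n^2\pi_4(n)$ (singly connected bonds) & $\ln n$ & $\asymp\ln n$\\
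$n^2\pi_5(n)$ & -- & $\asymp1/\ln n$\\
$l_{EP}/l_{FK}$ & $(\ln L)^{-1/2}$ & between $(\ln L)^{-b}$ and $(\ln L)^{-a}$\\
\hline
\end{tabular}
\caption{Logarithmic corrections at $q=4$.}
\label{tab}
\end{table}

The proof does not identify the exact power in~\eqref{eq:main}, and it does not cover spin interfaces. It does suggest a value for the power, by the following argument, which is heuristic.

Let $t=\ln L$, and let $y=d\ln m/dt\approx1/t$ be the effective dimension of the set of contacts. By sections 5.2 and 5.3, $\rho_4$ and $\rho_2$ should decay at rates proportional to $w\asymp m\rho_4$. Call these rates $g$ and $\vartheta g$. Then $dg/dt=yg-g^2$, so $g\approx2/t$. To find $\vartheta$, take $q$ slightly below $4$, with SLE parameter $\kappa$. There $y\approx(\kappa-4)/2$ is constant and $g\to y$, while $d_{FK}-d_{EP}=\kappa/8-2/\kappa\approx(\kappa-4)/4$. Hence $\vartheta=1/2$, and we expect $l_{EP}/l_{FK}\asymp1/\ln L$. The power $1/2$ of~\cite{aa} corresponds to keeping $g=y$ at $q=4$.

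With the prediction $l_{FK}\asymp L^{3/2}(\ln L)^{1/4}$ of~\cite{aa}, this would mean $l_{EP}\asymp L^{3/2}(\ln L)^{-3/4}$. The fitted dimensions of the perimeter and of the boundary should then deviate from $3/2$ in the ratio $-3$, rather than $-1$ as in~\cite{aa}. The values reported in~\cite{zs} give $-0.095/0.034\approx-2.8$.

\begin{thebibliography}{99}

\bibitem{schramm} O.~Schramm, Scaling limits of loop-erased random walks and uniform spanning trees, Isr. J. Math. 118 (2000) 221.

\bibitem{grimmett} G.~Grimmett, The Random-Cluster Model, Springer, 2006.

\bibitem{duplantier} B.~Duplantier, Conformally invariant fractals and potential theory, Phys. Rev. Lett. 84 (2000) 1363.

\bibitem{asikainen} J.~Asikainen et al., Fractal geometry of critical Potts clusters, Eur. Phys. J. B 34 (2003) 479.

\bibitem{adams} D.~A. Adams, L.~M. Sander, R.~M. Ziff, Fractal dimensions of the $Q$-state Potts model for complete and external hulls, J. Stat. Mech. (2010) P03004.

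\bibitem{zs} A.~Zatelepin, L.~Shchur, Duality of critical interfaces in Potts model: numerical check, arXiv:1008.3573.

\bibitem{cns} J.~L. Cardy, M.~Nauenberg, D.~J. Scalapino, Scaling theory of the Potts-model multicritical point, Phys. Rev. B 22 (1980) 2560.

\bibitem{aa} A.~Aharony, J.~Asikainen, Fractal dimensions and corrections to scaling for critical Potts clusters, arXiv:cond-mat/0206367.

\bibitem{oai1} OpenAI, Conformal limits of critical square-lattice random-cluster interfaces, preprint (2026), github.com/openai/math.

\bibitem{adhlm} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers, I.~Manolescu, Conformal invariance of the planar four-state Potts model and its random-cluster representation, arXiv:2610.08507.

\bibitem{oai2} OpenAI, Natural occupation measures for critical square-lattice FK interfaces, preprint (2026), github.com/openai/math.

\bibitem{wu} H.~Wu, Polychromatic arm exponents for the critical planar FK-Ising model, J. Stat. Phys. 170 (2018) 1177.

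\bibitem{dmt} H.~Duminil-Copin, I.~Manolescu, V.~Tassion, Planar random-cluster model: fractal properties of the critical phase, Probab. Theory Relat. Fields 181 (2021) 401.

\bibitem{ksl} L.~K\"ohler-Schindler, M.~Lehmkuehler, The fuzzy Potts model in the plane: scaling limits and arm exponents, Probab. Theory Relat. Fields 191 (2025) 287.

\bibitem{chen} H.-B. Chen, H.~Duminil-Copin, T.~He, F.~Jacopin, D.~Krachun, I.~Manolescu, J.~Xia, Critical exponents for planar random-cluster model with cluster-weight $q=4$, arXiv:2605.30030.

\bibitem{dst} H.~Duminil-Copin, V.~Sidoravicius, V.~Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$, Commun. Math. Phys. 349 (2017) 47.

\bibitem{dm} H.~Duminil-Copin, I.~Manolescu, Planar random-cluster model: scaling relations, Forum Math. Pi 10 (2022) e23.

\bibitem{gmm} L.~Gassmann, I.~Manolescu, M.~Mohanarangan, Generic arm separation for planar percolation models, arXiv:2611.26458.

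\bibitem{smirnov} S.~Smirnov, Towards conformal invariance of 2D lattice models, Proc. ICM Madrid, Vol.~II (2006) 1421.

\bibitem{dc} H.~Duminil-Copin, Divergence of the correlation length for critical planar FK percolation with $1\le q\le4$ via parafermionic observables, J. Phys. A 45 (2012) 494013.

\bibitem{gps} C.~Garban, G.~Pete, O.~Schramm, Pivotal, cluster, and interface measures for critical planar percolation, J. Amer. Math. Soc. 26 (2013) 939.

\bibitem{yao} C.-L. Yao, A CLT for winding angles of the arms for critical planar percolation, Electron. J. Probab. 18 (2013).

\bibitem{ksz} H.~Kesten, V.~Sidoravicius, Y.~Zhang, Almost all words are seen in critical site percolation on the triangular lattice, Electron. J. Probab. 3 (1998).

\end{thebibliography}
\end{document}
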